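\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\FT}{\mathsf{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sHom}{\mathcal{H}om}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
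\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\begin{document}
\title{A Fourier transform at $\ell=p$ and the non-vanishing of Montr\'eal functors for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Fourier transform for Banach--Colmez spaces with $p$-torsion coefficients and prove that it is an equivalence of categories for every vector bundle on the Fargues--Fontaine curve. We use it to define Montr\'eal functors from smooth mod $p$ representations of $\GL_n$ over any $p$-adic field (resp.\ of any inner form) to quasi-coherent multivariable $(\varphi,\Gamma)$-sheaves. An explicit finite family of these functors kills no nonzero representation.
\end{abstract}

\section{Introduction}

Z\'abr\'adi's multivariable $(\varphi,\Gamma)$-modules \cite{Z1} were introduced for the sake of the mod $p$ Langlands programme. They receive a generalization \cite{Z2} of Colmez's Montr\'eal functor \cite{Col}, and so they lead from smooth representations of $\GL_n(\Qp)$ to representations of a power of the Galois group. The main defect of this functor, and of Breuil's \cite{Br}, is that it may lose the representation. Both kill the trivial representation, and for $n>2$ I know of no published result showing that either is nonzero on a supersingular one (see \cite{JZ,Mar} for the state of the question). Here we define a larger family of functors and prove that finitely many of them detect every smooth representation.

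Let $K/\Qp$ be an extension of degree $d$, let $X$ be its Fargues--Fontaine curve, and let $\Div^1$ be the space of degree one divisors on $X$. For a finite set $\Delta$, the space $(\Div^1)^\Delta$ is the quotient of a product of punctured perfectoid discs, with coordinates $X_\alpha$, by the Lubin--Tate operators $\varphi_\alpha$ and the groups $\Gamma_\alpha\cong\cO_K^\times$ ($\alpha\in\Delta$). By a \emph{$(\varphi_\Delta,\Gamma_\Delta)$-sheaf} we mean a quasi-coherent complex of almost $\cO^+/\varpi$-modules on this quotient, in the sense of Mann \cite{Man}. A mod $p$ representation of $\operatorname{Gal}(\overline K/K)^\Delta$ gives a locally free one.

Put $\omega=\cO(d)$. Fix an integer $a$ and a partition of $\Delta$ into sets $\Delta_1,\dots,\Delta_{n-1}$ of sizes $\bm=(m_1,\dots,m_{n-1})$. A point $(x_\alpha)$ of $(\Div^1)^\Delta$ determines line bundles
\begin{equation}\label{chain}
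L_n:=\cO(a)\ ,\qquad L_j:=(L_{j+1}\otimes\omega)\Big(-\sum_{\alpha\in\Delta_j}x_\alpha\Big)\ .
\end{equation}
A smooth mod $p$ representation $\pi$ of $\GL_n(K)$ is a sheaf on the stack of rank $n$ bundles, supported at the trivial bundle. We integrate it against a generic character over all successive extensions of the $L_j$, and obtain a $(\varphi_\Delta,\Gamma_\Delta)$-sheaf $\W_{a,\bm}(\pi)$. For $K=\Qp$, $a=0$ and $\bm=(1,\dots,1)$ this is a derived analogue of the functor of \cite{Z2}. Our main result (Cor.\ \ref{main}) is the following.
\begin{quote}
\emph{Let $n\geq2$ and fix $a\geq 3\cdot2^{n-1}$. If $\pi\neq0$ then $\W_{a,\bm}(\pi)\neq0$ for one of the finitely many $\bm$ with $\sum_jjm_j=na+d\binom n2$.}
\end{quote}
There is no hypothesis on $p$, $K$ or $\pi$. The result extends to all inner forms of $\GL_n$, including the unit groups of division algebras, which have no unipotent elements. We prove no finiteness property of $\W_{a,\bm}(\pi)$, so we do not claim that it comes from a finite dimensional Galois representation.

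The tool, and our second main result (Thm.\ \ref{fourier}), is Fourier inversion at $\ell=p$.
\begin{quote}
\emph{For every family $\cE$ of vector bundles on $X$, the Fourier transform is an equivalence between sheaves on the stack $[H^1(\cE)/H^0(\cE)]$ and sheaves on $H^0(\cE^\vee\otimes\omega)$.}
\end{quote}
The $\ell$-adic transform of Ansch\"utz and Le Bras \cite{AL} starts from a nontrivial smooth character of $K$, and no such character exists with values in a field of characteristic $p$. We use instead the tautological character $H^0(\omega)\to(\cO^+)^\times$. As a result $\omega$ plays the role of a canonical bundle, as if $X$ had genus $g$ with $2g-2=d$.

Fourier inversion expands $\pi$ into the $\W_{a,\bm}(\pi)$ and degenerate terms, and the difficulty is to remove the latter. We show that the vanishing of the $\W_{a,\bm}(\pi)$ forces certain integrals over $B_{dR}^+$-lattices to vanish. These give a recursion for the degenerate terms, whose only solution with bounded degrees is zero.

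\subsection{Acknowledgements}

Several ideas are borrowed. For the trivial bundle, Thm.\ \ref{fourier} is a geometric form of the Amice transform. The link between the Iwasawa algebra of $\cO_K$ and divisors of degree $d$ is exploited in \cite{BHHMS} and goes back to Fargues, whose draft \emph{Premiers pas en Langlands $p$-adique g\'eom\'etrique} I have not been able to consult. The mirabolic Fourier expansion is due to Piatetski-Shapiro and Shalika, and its geometric form to Drinfeld and Laumon \cite{Lau}. Lemma \ref{J} and Prop.\ \ref{hecke} adapt standard arguments from \cite{FGV}. Step 4 in the proof of Thm.\ \ref{nonvan} imitates the computation of an unramified Jacquet integral \cite{CS}. For $D$-modules on complex curves, non-vanishing theorems for Whittaker coefficients are due to Beraldo \cite{Ber} and to F{\ae}rgeman and Raskin \cite{FR}.

\section{Sheaves on Banach--Colmez spaces}

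\subsection{Definitions and the six functors}

Let $C$ be a complete algebraically closed nonarchimedean field over the residue field of $K$, with pseudo-uniformizer $\varpi$, and put $\Lambda:=\cO_C/\varpi$. All v-stacks are small and lie over $*=\Spa(C,\cO_C)$. An \emph{extension} $C'$ of $C$ is always complete and algebraically closed, and a \emph{stalk} is a pullback to some $\Spa(C',\cO_{C'})$. Since $C$ is arbitrary, we rename $C'$ to $C$ when we study a stalk.

Write $\cD(Y)$ for the derived category of solid almost $\cO_Y^+/\varpi$-modules and $\one$ for its unit. We use the following results of Mann \cite[\S1.2]{Man} and Hansen--Mann \cite{HM}.
\begin{enumerate}[(S1)]
\item $\cD$ satisfies v-hyperdescent. If $\Spa(A,A^+)$ is totally disconnected, or is the perfectoid closed disc, then its category is the derived category of solid almost $A^+/\varpi$-modules.
\item There is a colimit-preserving functor $f_!$ for every \emph{bdcs} map $f$ ($p$-bounded, locally compactifiable, representable in locally spatial diamonds), and for maps which become bdcs on a cohomologically smooth cover of the source. It is compatible with composition and base change, satisfies the projection formula, and equals $f_*$ for proper $f$. Smooth maps of adic spaces over $\Qp$ are cohomologically smooth.
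\item For a $p$-adic Lie group $G$, $\cD([*/G])$ is the derived category of smooth representations of $G$ on solid almost $\Lambda$-modules. The map $f\colon[*/G]\to*$ is cohomologically smooth, and $f^!\one$ is an $\Fp^\times$-valued character in degree $-\dim G$.
\item The functor $-\otimes\cO^+/\varpi$ from overconvergent \'etale $\Fp$-complexes to Frobenius modules in $\cD(Y)$ is fully faithful.
\end{enumerate}
We write $f_!M$ as an integral $\int M$ over the fibres of $f$. In this notation (S2) permits substituting parameters, changing the order of integration, and taking out factors that do not depend on the variable. We write $\approx$ for an isomorphism up to a shift. An object is \emph{discrete} if on every strictly totally disconnected space it is a complex of ordinary almost modules.

\begin{lem}\label{basic}
\begin{enumerate}[(i)]
\item A discrete object whose stalks vanish is zero.
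\item If $i$ is a closed immersion with open complement $j$, then $j_!j^*M\to M\to i_*i^*M$ is an exact triangle for all $M$.
\item If $f$ is bdcs and partially proper, then $f_!$ preserves discrete objects.
\end{enumerate}
\end{lem}
\begin{proof}
We may work over a strictly totally disconnected $Z=\Spa(A,A^+)$. An $A^+/\varpi$-module is a sheaf on $\pi_0(Z)$, and its stalks there are almost isomorphic to stalks in our sense. This gives (i). A closed sub-v-sheaf of $Z$ is the preimage of a closed subset of $\pi_0(Z)$. This gives (ii) for $M=\one$, with discrete terms, and the projection formula gives the rest of (ii).

If $f$ is proper, then $f_*$ has finite cohomological dimension by $p$-boundedness. So in (iii) we may assume that $M$ is bounded below. Then $f_*M$ is computed by a strictly totally disconnected hypercover and is discrete. In general the source of $f$ is taut, so its maximal Hausdorff quotient is locally compact \cite[\S\S13, 18]{Sch}. Write $M=\varinjlim j_{U!}j_U^*M$, where $U$ runs over the preimages of relatively compact open sets. Each term is discrete by (ii) and is supported on a subspace proper over $Z$.
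\end{proof}

Let $X_S$ be the Fargues--Fontaine curve of $K$ over $S$, and $X:=X_C$. For a vector bundle or a torsion sheaf $\cE$ on $X_S$ let $\bV(\cE)\to S$ be the v-sheaf of its sections. For a vector bundle let $\bH(\cE)\to S$ be the Picard stack of extensions of $\cO$ by $\cE$. For a closed point $x\in X$ let $B$ be the completed local ring $B_{dR}^+$ at $x$, regarded as a v-sheaf. Let $t$ be a uniformizer of $B$, and $F:=B[1/t]$. Thus $B/t$ is the affine line over an untilt of $C$ of characteristic $0$. We need the following facts from \cite{FF}, \cite[II.2, II.3, III.3]{FS} and \cite[\S19]{SW}.
\begin{enumerate}[(C1)]
\item $X$ has the same coherent sheaves as a Dedekind scheme whose closed points have degree one. A bundle on $X$ with nonnegative slopes is globally generated and has no $H^1$. We have $\bH(\cO^r)=[*/K^r]$, and $\bH(\cE)=[*/\bV(\cE)]$ if the slopes of $\cE$ are positive.
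\item $\bV(\cE)\to S$ is partially proper and representable in locally spatial diamonds. So is $\bH(\cE)\to S$ if the slopes are negative.
\item A \emph{framing} $\widehat\cE_x\cong B^r$ and a lattice $\Xi\subset F^r$ define a modification $\cE_\Xi$ of $\cE$ at $x$. Locally in the v-topology every bundle is trivial away from $x$, and every inclusion of lattices can be refined to a chain with invertible $B/t$-modules as quotients.
\end{enumerate}

An \emph{affine fibration} is a finite composite of torsors under locally free $B/t$-modules of finite rank. The point $x$ may vary from one step to the next.

\begin{lem}\label{affine}
If $q$ is an affine fibration of relative dimension $\delta$, then $q_!q^*M\cong M[-2\delta]$ naturally in $M$.
\end{lem}
\begin{proof}
We may assume that $M=\one$ and that $q$ is a single torsor. It is the complement of a hyperplane in a projective bundle $\overline q$. After fixing $\mu_p\cong\Fp$, the powers of $c_1(\cO(1))$ give a map $\bigoplus_{i=0}^\delta\one[-2i]\to\overline q_*\one$. It is an isomorphism on stalks by the primitive comparison theorem \cite[Thm.\ 5.1]{Sch13}, hence an isomorphism. The same holds for the hyperplane, and we conclude by Lemma \ref{basic}(ii).
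\end{proof}

Let $V$ be the unipotent radical of a standard parabolic in a general linear group. Choose a central series $V^{(i)}$ of $V$ which is normalized by the Borel subgroup and has root groups as quotients. Call a family of subgroups of $V(F)$ \emph{regular} if its graded pieces have the form $t^\nu B$ with constant exponents $\nu$. This includes the case of a family of lattices.

\begin{lem}\label{regular}
If $H'\subseteq H$ are regular and $P\to Y$ is an $H$-torsor, then $P/H'\to Y$ is an affine fibration.
\end{lem}
\begin{proof}
Put $H_i:=H'(H\cap V^{(i)}(F))$. As the series is central, $H_{i+1}$ is normal in $H_i$. The quotient has the form $t^\nu B/t^{\nu'}B$, which we filter by powers of $t$.
\end{proof}

For an exact sequence $0\to\cE'\to\cE\to\cQ\to0$, the fibre of $\bH(\cE')\to\bH(\cE)$ over $0$ is $\bV(\cQ)$. We write $\partial\colon\bV(\cQ)\to\bH(\cE')$ for the resulting map. If $\cQ$ is torsion then $\bH(\cE')\to\bH(\cE)$ is a $\bV(\cQ)$-torsor. In particular $\bH(\cE(-Rx))\to\bH(\cE)$ is an affine fibration.

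By (C3) we have $\cE(-Rx)\subset\cO^r\subset\cE(Rx)$ v-locally, for large $R$. So $\bH(\cE(-Rx))$ is locally the quotient of an affine fibration by $K^r$, and $\bV(\cE)$ is locally closed in a $K^r$-torsor over an affine fibration. Both are therefore $p$-bounded, by the permanence properties of this notion (see \cite[\S3.5]{Man} and \cite{ALM}). Hence we can integrate along $\bV(\cE)$ and $\bH(\cE)$. By Lemmata \ref{basic} and \ref{affine} these integrals preserve discreteness. We shall use this, together with Lemma \ref{basic}(i), without further comment.

\subsection{Vanishing properties}

Let $\omega\cong\cO(d)$ be the pullback of $\cO(1)$ from the curve of $\Qp$. On that curve $u\mapsto\log[u]$ identifies $1+\cO^{\circ\circ}$ with $\bV(\cO(1))$ \cite[II.2.2]{FS}. So the trace of $K/\Qp$ gives a character
\[
\bV(\omega)=K\otimes_{\Qp}(1+\cO^{\circ\circ})\longrightarrow 1+\cO^{\circ\circ}\longrightarrow(\cO^+/\varpi)^\times\ .
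\]
It defines a multiplicative line bundle $\cL$ on $\bH(\omega)=[*/\bV(\omega)]$. Put $\cE^\dagger:=\sHom(\cE,\omega)$ and
\[
\langle e,s\rangle:=\cL(s_*e)\qquad(e\in\bH(\cE),\ s\in\bV(\cE^\dagger))\ .
\]
This line bundle is multiplicative in each variable, and $\langle g_*e,s\rangle=\langle e,s\circ g\rangle$ for a map $g$ of bundles. The maps $s\colon\cO^r\to\omega$ correspond bijectively to the continuous characters $\chi\colon K^r\to1+\mathfrak m_C$, and $\langle\cdot,s\rangle$ is then $\chi\bmod\varpi$.

\begin{lem}\label{amice}
Let $G=\Qp^b$. Then $\int_{[*/G]}\one\cong\one[-b]$, and $\int_{[*/G]}\chi=0$ for every nontrivial continuous character $\chi\colon G\to1+\mathfrak m_C$. If $M\in\cD([*/G])$ is discrete and $\int M\otimes\chi=0$ for all $\chi$ over all extensions of $C$, then $M=0$.
\end{lem}
\begin{proof}
Integrating over one factor at a time, we may assume $b=1$. Put $A:=\Lambda[T^{1/p^\infty}]$ and let $p^{-i}\in G$ act as $1+T^{1/p^i}$. Smooth representations are then the $T$-power torsion $A$-modules. Since $G$ has no nontrivial character with values in $\Fp^\times$, (S3) shows that $\int[1]$ is left adjoint to inflation. Hence
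\[
\int M\otimes\chi\cong M\otimes^L_{A,\,T\mapsto z}\Lambda\,[-1]\ ,\qquad z:=\chi(1)^{-1}-1\ .
\]
Take $M=\one=\varinjlim A/(T^{1/p^i})$. The tensor product is the colimit of the complexes $[\Lambda\xrightarrow{z^{1/p^i}}\Lambda]$. The transition maps are the identity on the target and $z^{(p-1)/p^{i+1}}$ on the source. For $z=0$ we get $\Lambda$. For $z\neq0$ we get the cone of $\mathfrak m_C\otimes\Lambda\to\Lambda$, which is almost zero.

For the last statement regard $M$, by (S1), as a discrete object on the perfectoid closed disc with coordinate $T$. Its stalks at $|T|<1$ vanish by assumption. Those at $|T|=1$ vanish because $M$ is $T$-power torsion.
\end{proof}

\begin{pro}\label{orthH}
The object $\theta_\cE:=\int_{\bH(\cE)}\one\in\cD(S)$ is v-locally isomorphic to $\one[2\deg\cE-d\rk\cE]$. If $S=*$, then $\theta_\cE\approx\one$ and $\int_{\bH(\cE)}\langle e,s\rangle=0$ for every nonzero $s\colon\cE\to\omega$.
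\end{pro}
\begin{proof}
Let $r=\rk\cE$. By (C3) there is v-locally a common subsheaf $\cE'$ of $\cE$ and $\cO^r$ such that $\bH(\cE')$ is an affine fibration over both $\bH(\cE)$ and $\bH(\cO^r)$. For $S=*$ no localization is needed. So the statements on $\theta_\cE$ follow from Lemmata \ref{affine} and \ref{amice}.

Now choose a nonzero $s'\colon\cO^r\to\omega$. Identify the generic fibres of $\cE$ and $\cO^r$ so that $s$ corresponds to $s'$, and put $\cE':=\cE\cap\cO^r$. The same lemmata give
\[
\int_{\bH(\cE)}\langle e,s\rangle\approx\int_{\bH(\cE')}\langle e,s|_{\cE'}\rangle\approx\int_{\bH(\cO^r)}\langle e,s'\rangle=0\ .\qedhere
\]
\end{proof}

\begin{pro}\label{orthV}
Let $\cQ$ be a torsion coherent sheaf on $X$ or a bundle with nonnegative slopes. If $e\in\Ext^1(\cQ,\omega)$ is nonzero, then $\int_{s\in\bV(\cQ)}\cL(s^*e)=0$.
\end{pro}
\begin{proof}
Choose an exact sequence $0\to\cE\to\cO^r\to\cQ\to0$. Since $H^1(\omega)=0$, the class $e$ is its pushout along some $\sigma\colon\cE\to\omega$. Let $f\colon\bH(\cE)\to\bH(\cO^r)=[*/K^r]$ be the natural map and put $M:=f_!\langle\cdot,\sigma\rangle$. The fibre of $f$ is $\bV(\cQ)$, so our integral is the complex underlying the representation $M$. For $\chi\colon\cO^r\to\omega$ over any extension of $C$ we have
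\[
\int_{[*/K^r]}M\otimes\chi=\int_{\bH(\cE)}\langle\cdot,\sigma+\chi|_\cE\rangle\ .
\]
The class $e$ stays nonzero over the extension, so $\sigma+\chi|_\cE\neq0$. The right hand side vanishes by Prop.\ \ref{orthH}. Hence $M=0$ by Lemma \ref{amice}.
\end{proof}

\section{The equivalence of categories}

Let $S$ be a v-stack and $\cE$ a vector bundle on $X_S$. Put $\bH:=\bH(\cE)$ and $\bV:=\bV(\cE^\dagger)$. We define $\FT\colon\cD(\bH)\to\cD(\bV)$ and $\FT'\colon\cD(\bV)\to\cD(\bH)$ by
\[
(\FT M)(s):=\int_{e\in\bH}M(e)\otimes\langle e,s\rangle\ ,\qquad(\FT'N)(e):=\int_{s\in\bV}N(s)\otimes\langle e,-s\rangle\ .
\]
Both functors commute with base change in $S$.

\begin{thm}\label{fourier}
The functors $\FT$ and $\FT'$ are equivalences of categories. Both composites are isomorphic to the tensor product with the invertible object $\theta_\cE$.
\end{thm}
\begin{proof}
\emph{Step 1. The composite $\FT\FT'$.} Its kernel on $\bV\times_S\bV$ is $(s,s')\mapsto(\FT\one)(s-s')$. By Prop.\ \ref{orthH}, $\FT\one$ vanishes off the zero section, which is closed by (C2). So $\FT\one=0_*\theta_\cE$ by Lemma \ref{basic}(ii), and $\FT\FT'\cong\theta_\cE\otimes-$. It remains to show that $\FT'$ is an equivalence. This is local on $S$, and it suffices to find a right inverse.

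\emph{Step 2. Bundles with negative slopes.} In this case the zero section of $\bH$ is closed and $\cE^\dagger$ has positive slopes. The argument of Step 1, with Prop.\ \ref{orthV} for $\cQ=\cE^\dagger$, gives $\FT'\FT\cong\theta'\otimes-$ where $\theta':=\int_\bV\one$. We have $\FT(0_!\one)=\one$. Compute $\FT\FT'\FT(0_!\one)$ in two ways and restrict to the zero section. This gives $\theta'\cong\theta_\cE$, so $\theta'$ is invertible.

\emph{Step 3. The general case.} Locally on $S$ we may choose $R$ so that $\cE_1:=\cE(-Rx)$ has negative slopes. We use the index $1$ for the objects attached to $\cE_1$. Let $\cQ:=\cE/\cE_1$. Then $q\colon\bH_1\to\bH$ is a $\bV(\cQ)$-torsor, $i\colon\bV\to\bV_1$ is a closed immersion, and $q^*\FT'\cong\FT_1'i_*$. For $M\in\cD(\bH)$ and $s\in\bV_1$ consider
\[
\int_{v\in\bV(\cQ)}\int_{e\in\bH_1}M(qe)\otimes\langle e+\partial v,s\rangle\ .
\]
After the substitution $e\mapsto e-\partial v$, Lemma \ref{affine} shows that this is a shift of $\FT_1q^*M$. On the other hand it equals $\FT_1q^*M\otimes\int_v\langle\partial v,s\rangle$. A geometric point $s\notin\bV$ has nonzero image in $\Ext^1(\cQ,\omega)$, so the second factor vanishes off $\bV$ by Prop.\ \ref{orthV}. Therefore $\FT_1q^*M\cong i_*N$ with $N:=i^*\FT_1q^*M$. By Step 2 we get $q^*\FT'N\cong\theta_{\cE_1}\otimes q^*M$. Applying $q_!$ gives $\FT'N\cong\theta_{\cE_1}\otimes M$, naturally in $M$.
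\end{proof}

\begin{cor}
We have the Poisson summation formula $\int_{\bV(\cE^\dagger)}\one\cong\theta_\cE\otimes\int_{\bV(\cE)}\one$. Moreover, if all slopes of a bundle $\cQ$ on $X$ exceed $d$, then $R\Gamma_{\text{\rm\'et}}(\bV(\cQ),\Fp)=\Fp$.
\end{cor}
\begin{proof}
For the first statement pull back $\FT'\one\cong\theta_\cE\otimes0_!\one$ along $0$, noting that $S\times_\bH S=\bV(\cE)$. For the second write $\cQ=\cE^\dagger$, where $\cE$ has negative slopes. Then $0$ is a closed immersion, so $R\mathrm{End}(\one_\bV)=R\mathrm{End}(0_*\one)=R\mathrm{End}(\one_*)$. Now apply (S4).
\end{proof}

\section{The case of $\GL_n$}

\subsection{The functors $\W$}

Let $M$ be a discrete object on the stack $\Bun_n$ of rank $n$ bundles. A \emph{chain} $L_\bullet$ of length $k$ consists of line bundles $L_1,\dots,L_k$ and fibrewise nonzero maps $\xi_j\colon L_j\to L_{j+1}\otimes\omega$. For a bundle $\cA$ of rank $r=n-k\geq0$, let $\cN(\cA;L_\bullet)$ be the stack of bundles $\cE$ with an increasing filtration whose graded pieces are identified with $\cA,L_1,\dots,L_k$. It is a tower of stacks of type $\bH$. Let $e_j$ be the extension of $L_{j+1}$ by $L_j$ occurring in $\cE$, and put
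\[
\Psi(\cE):=\bigotimes_{j=1}^{k-1}\langle e_j,\xi_j\rangle\ ,\qquad w(\cA;L_\bullet):=\int_{\cN(\cA;L_\bullet)}M(\cE)\otimes\Psi(\cE)\ .
\]
We define
\[
\W_{a,\bm}(M):=w(0;L_\bullet)\in\cD((\Div^1)^\Delta)\ ,
\]
where $L_\bullet$ is the chain \eqref{chain}. This only depends on the restriction of $M$ to bundles of degree $na+d\binom n2-\sum_jjm_j$.

Let $\cE_0$ be a semistable bundle of rank $n$. Its automorphism group $G$ is an inner form of $\GL_n(K)$, and every inner form arises in this way. There is a partially proper open immersion $j\colon[*/G]\to\Bun_n$ \cite[III.4.5]{FS}. For a complex $\pi$ of smooth representations of $G$ over a field of characteristic $p$ we put
\[
\W_{a,\bm}(\pi):=\W_{a,\bm}\big(j_!(\pi\otimes_{\Fp}\Lambda)\big)\ .
\]

\subsection{Local integrals}

Let $x\in X$ be a closed point and $\eta$ a generator of $\widehat\omega_x$. For $z\in F/B$ put $\psi(z):=\cL(\partial(z\eta))$. We normalize the sign of $\partial$ so that adding $\partial v$ to an extension class changes a local splitting at $x$ by $v$. For a $B$-module $T$ of finite length we have $\Ext^1(T,\omega)=\operatorname{Hom}_B(T,F/B)$. So Prop.\ \ref{orthV} says that
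\begin{equation}\label{orthloc}
\int_{v\in T}\psi(\beta(v))=0\quad\text{for every nonzero $B$-linear }\beta\colon T\to F/B\ .
\end{equation}
By Lemma \ref{basic}(ii) it follows that
\begin{equation}\label{gauss}
\int_{z\in t^{-\lambda}B^\times/B}\psi(\pm z)\cong\begin{cases}\one[-1]&\text{if }\lambda=1\\0&\text{if }\lambda\geq2\ .\end{cases}
\end{equation}

Let $\cA$ and $L_\bullet$ be defined over $C$, and assume that no $\xi_j$ vanishes at $x$. Choose a basis $f_1,\dots,f_r$ of $\widehat\cA_x$ and generators $l_j$ of $\widehat L_{j,x}$ with $\xi_j(l_j)=l_{j+1}\otimes\eta$. A splitting at $x$ of the filtration of $\cE\in\cN(\cA;L_\bullet)$ is then a framing. The splittings form a torsor under $V(B)$, where $V$ is the unipotent radical of type $(r,1,\dots,1)$. Take $R$ so large that $V(t^RB)$ fixes all the lattices $\Xi$ under consideration. Let $\widetilde\cN$ classify $\cE$ together with a splitting modulo $V(t^RB)$, and put
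\[
J(\Xi):=\int_{\widetilde\cN}M(\cE_\Xi)\otimes\Psi(\cE)\ .
\]
Call a family of lattices \emph{triangular} if, in the basis $f_1,\dots,f_r,l_1,\dots,l_k$, it is locally spanned by the columns of an upper triangular matrix with fixed powers of $t$ on the diagonal. Over a geometric point every lattice is triangular. We write the column belonging to $l_j$ as $t^{-\lambda_j}(l_j+z_{j-1}l_{j-1}+\cdots)$, and denote by $\Xi_0\subset F^r$ the span of the first $r$ columns.

\begin{lem}\label{J}
Let $\Xi$ be a triangular family. If $\lambda_1\leq\dots\leq\lambda_k$, then
\[
J(\Xi)\approx w\big(\cA_{\Xi_0};L_1(\lambda_1x),\dots,L_k(\lambda_kx)\big)\otimes\psi(-z_1-\dots-z_{k-1})\ .
\]
Otherwise $J(\Xi)=0$.
\end{lem}
\begin{proof}
The bundle $\cE_\Xi$ is filtered with graded pieces $\cA_{\Xi_0}$ and $L_j(\lambda_jx)$. Let $q$ be the map $\cE\mapsto\cE_\Xi$ from $\widetilde\cN$ to the stack of such filtered bundles. To give $\cE$ with a splitting is the same as to give $\cE_\Xi$ with a filtered isomorphism of its completion onto $\Xi$ which is the identity on the graded pieces. These isomorphisms form a torsor under the stabilizer $V_\Xi\subset V(F)$ of $\Xi$. This group is the conjugate of $V(B)$ by our triangular matrix, so it is regular. Hence $q$ is an affine fibration with fibre $V_\Xi/V(t^RB)$.

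The splitting lifts $e_j$ to a class $\widetilde e_j\in\bH(\sHom(L_{j+1},L_j)(-Rx))$. The corresponding class of $\cE_\Xi$ is the image of $\widetilde e_j$ plus $\partial z_j$. If the $\lambda_j$ increase, then the $\xi_j$ remain regular on the modified line bundles, and $\Psi(\cE_\Xi)=\Psi(\cE)\otimes\psi(\sum z_j)$. Lemma \ref{affine} gives the formula.

Otherwise consider a geometric fibre of $q$ and a point $\cE$ in it. The point corresponding to $g\in V_\Xi$ has underlying bundle $\cE_{gB^n}$. Its classes are $e_j+\partial g_j$, where $g_j$ is the coefficient of $l_j$ in $gl_{j+1}$. So on this fibre the integrand is a constant object tensored with $\psi(\sum g_j)$. The map $g\mapsto(g_j)$ is an affine fibration onto $\prod_jt^{\lambda_{j+1}-\lambda_j}B/t^RB$. One of the exponents is negative, so the integral over the fibre vanishes by \eqref{orthloc}.
\end{proof}

The next statement explains the role of the variables; it is not used later. For $1\leq i<n$ let $(T_iM)(\cE,x):=\int M(\cE')$ be the $i$th Hecke transform. The integral runs over the subsheaves $\cE(-x)\subset\cE'\subset\cE$ of colength $i$, and $x$ varies in $\Div^1$.

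\begin{pro}\label{hecke}
Let $\bm'$ be obtained from $\bm$ by adding a new variable $x$ to $\Delta_i$. On the locus where $x$ differs from all the $x_\alpha$ we have $\W_{a,\bm'}(M)\cong\W_{a,\bm}(T_iM)$.
\end{pro}
\begin{proof}
Stratify the space of the $\cE'$ into Schubert cells for the flag of $\cE$. They are indexed by the sequences $\lambda\in\{-1,0\}^n$ with sum $-i$. By Lemma \ref{J} with $r=0$, applied to stalks, only the increasing sequence contributes. On that cell $\cE'$ has graded pieces $L_1(-x),\dots,L_i(-x),L_{i+1},\dots,L_n$. It determines $\cE$ by pushout, and $\Psi(\cE)=\Psi(\cE')$.
\end{proof}

So if $T_iM\approx M\boxtimes\bigwedge^i\rho$ for a Galois representation $\rho$ and all $i$, then off the diagonals $\W_{a,\bm}(M)$ is a constant complex tensored with $\boxtimes_i(\bigwedge^i\rho)^{\boxtimes m_i}$.

\begin{lem}\label{radon}
Let $r\geq1$ and $\nu\geq0$, and let $N$ be a discrete object on the stack of bundles of rank $r$ and of a fixed degree. For $y\in t^{-\nu}B^{r-1}/B^{r-1}$ put $\Theta_y:=B^{r-1}+B(f_r+y)\subset F^r$. Assume that $\int_yN(\cA_{\Theta_y})=0$ for all framed bundles $\cA$ of this degree over all extensions of $C$. Then $N=0$.
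\end{lem}
\begin{proof}
There is nothing to prove if $r=1$ or $\nu=0$. Otherwise we show that the assumption holds for $\nu-1$. Fix $\cA$ and put $\Theta:=B^{r-1}+t^\nu Bf_r$. Consider the space of lattices $\Theta+Bz$, where $z$ is part of a basis of $t^{-\nu}\Theta$. It maps to the projective space $\mathbb P$ of lines in $t^{-\nu}\Theta/t^{1-\nu}\Theta$. Let $N'\in\cD(\mathbb P)$ be the integral of $N$ along the fibres.

The $\Theta_y$ form the preimage of the complement of a hyperplane, and $\GL(\Theta)$ permutes the hyperplanes transitively. So the assumption gives $\int_{\mathbb P\setminus H}N'=0$ for all hyperplanes $H$. Fix a geometric point $z\in\mathbb P$ and integrate this over all $H\ni z$. The pairs $(z',H)$ with $z\in H$ and $z'\notin H$ form an affine fibration over $\mathbb P\setminus\{z\}$. Hence $\int_{\mathbb P\setminus\{z\}}N'=0$.

By Lemma \ref{basic}(ii), the map from the constant object $\int_{\mathbb P}N'$ to $N'$ is now an isomorphism on stalks. So $N'$ is constant, and $\int_{\mathbb P\setminus H}N'=0$ forces $N'=0$. The stalk of $N'$ at the line spanned by $f_r$ is the integral for $\nu-1$.
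\end{proof}

\subsection{From global to local vanishing}

For a line bundle $L$ on $X$ let $\cP_i(L)$ be the stack of rank $i$ bundles with a surjection onto $L$. It is $\bH(\sHom(L,\cA))$ for the universal bundle $\cA$ over $\Bun_{i-1}$. So a discrete object $N$ on $\cP_i(L)$ has a Fourier transform $\widehat N(\cA,\xi)$, where $\xi\colon\cA\to L\otimes\omega$. For a nonzero subsheaf $L'\subseteq L\otimes\omega$, let $\Phi_{L'}N$ be the pullback of $\widehat N$ to $\cP_{i-1}(L')$.

We write $\Phi^kN=0$ if all $k$-fold iterates of these operations, over all extensions of $C$, vanish on $N$. For $k=0$ this means $N=0$. For a chain $L_\bullet$ of length $k$, with $M$ pulled back to $\cP_n(L_k)$, the definitions give
\begin{equation}\label{wPhi}
w(\cA;L_\bullet)=\big(\Phi_{L_1}\cdots\Phi_{L_{k-1}}M\big)^{\wedge}(\cA,0)\ .
\end{equation}

For $r\geq1$ and $k\geq0$ let $V_{r,k}\subset\GL_{r+k}$ be the unipotent radical of type $(r,1,\dots,1)$. Put $(c_1,\dots,c_{r+k}):=(1,\dots,1,2,4,\dots,2^k)$, with $r$ entries equal to $1$. Let $U_{r,k}$ be the group of those $u\in V_{r,k}(F)$ with $u_{ij}\in t^{c_i-c_j}B$. We regard $S_{r,k}:=U_{r,k}/V_{r,k}(B)$ as the space of lattices $\Xi=uB^{r+k}$, and put
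\[
\psi(\Xi):=\psi(u_{r,r+1}+\dots+u_{r+k-1,r+k})\ .
\]
These lattices satisfy
\begin{equation}\label{bounds}
t^{2^k-1}B^{r+k}\subseteq\Xi\subseteq\bigoplus_it^{c_i-2^k}B\subseteq t^{1-2^k}B^{r+k}\ .
\end{equation}
For $k\geq1$ put $\Omega:=\bigoplus_{i<r+k}t^{c_i-2^k}B$, and let $b$ be the last basis vector. The points of $S_{r,k}$ are the lattices $\Xi'+B(b+v)$ with $\Xi'\in S_{r,k-1}$ and $v\in\Omega/\Xi'$. In these terms $\psi(\Xi)=\psi(\Xi')\otimes\psi(\varepsilon(v))$, where $\varepsilon$ is the last coordinate on $F^{r+k-1}$.

\begin{pro}\label{globloc}
Let $N$ be a discrete object on $\cP_{r+k}(L)$ with $\Phi^kN=0$. Let $\cE\twoheadrightarrow L$ be framed at $x$ so that the surjection is the last coordinate, for some generator of $\widehat L_x$. Then $\int_{S_{r,k}}N(\cE_\Xi)\otimes\psi(\Xi)=0$.
\end{pro}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $\cA$ be the kernel of $\cE\to L$. For large $R$ the framing gives an extension $e_0$ of $L$ by $\cA(-Rx)$. If $\Xi=\Xi'+B(b+v)$, then $\cE_\Xi$ is the extension $e_0+\partial v$ of $L$ by $\cA_{\Xi'}$.

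We apply Thm.\ \ref{fourier} to the bundle $\sHom(L,\cA_{\Xi'})$ over $S_{r,k-1}$. Its object $\theta$ is a shift of $\one$. Indeed, its stack $\bH$ is an $\Omega/\Xi'$-torsor, hence an affine fibration, over the stack $\bH$ of the constant bundle $\sHom(L,\cA_\Omega)$. So up to a shift our integral is
\[
\int_{\Xi'}\int_{\xi\colon\cA_{\Xi'}\to L\otimes\omega}\psi(\Xi')\otimes\widehat N(\cA_{\Xi'},\xi)\otimes\langle e_0,-\xi\rangle\otimes\int_{v\in\Omega/\Xi'}\psi(\varepsilon(v)-\xi(v))\ .
\]
By \eqref{orthloc} the innermost integral vanishes off the closed locus $(\xi-\varepsilon)(\Omega)\subseteq B$. On this locus it is a shift of $\one$. Let $Z$ be the space of maps $\xi\colon\cA(-Rx)\to L\otimes\omega$ satisfying this condition. Every $\xi\in Z$ is regular on every $\cA_{\Xi'}$, because $\Xi'\subseteq\Omega$ and $\varepsilon(\Xi')=B$. So the locus is $S_{r,k-1}\times Z$, and it suffices to show that
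\begin{equation}\label{inner}
\int_{\Xi'}\widehat N(\cA_{\Xi'},\xi)\otimes\psi(\Xi')=0
\end{equation}
for each geometric point $\xi$ of $Z$.

Let $g$ be the identity matrix with its last row replaced by $\xi$. By \eqref{bounds} for $k-1$ we have $\Xi'\subseteq t^{2^{k-1}}\Omega$, and therefore
\[
(g-1)\Xi'\subseteq t^{2^{k-1}}B^{r+k-1}\subseteq t\Xi'\ .
\]
Thus $g$ fixes every $\Xi'$, including the standard lattice. Composing the framing of $\cA$ with $g$ changes none of the $\cA_{\Xi'}$, and it turns $\xi$ into the last coordinate. Now \eqref{inner} is the induction hypothesis for $\Phi_{L'}N$ with $L':=\xi(\cA)$.
\end{proof}

\subsection{Non-vanishing}

\begin{thm}\label{nonvan}
Let $n\geq2$. Let $M$ be a discrete object on $\Bun_n$ whose stalks vanish at all bundles having a slope greater than some fixed $\mu$. Fix an integer $a\geq\mu+3\cdot2^{n-1}$. If $\W_{a,\bm}(M)=0$ for all $\bm$, then $M=0$.
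\end{thm}

\begin{cor}\label{main}
Let $G$ be the automorphism group of a semistable bundle of rank $n\geq2$ and slope $\mu$, and fix $a\geq\mu+3\cdot2^{n-1}$. The finitely many functors $\W_{a,\bm}$ with $\sum_jjm_j=n(a-\mu)+d\binom n2$ are jointly conservative on the derived category of smooth mod $p$ representations of $G$. In particular, every nonzero representation has nonzero image under one of them.
\end{cor}
\begin{proof}
The functors are triangulated, and those with other indices $\bm$ vanish for degree reasons. If $\pi$ is not acyclic, then $\pi\otimes_{\Fp}\Lambda$ is not almost zero. Now apply the theorem to $j_!(\pi\otimes_{\Fp}\Lambda)$.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{nonvan}]
The argument has five steps. We also write $M$ for its pullback to $\cP_n(\cO(a))$.

\emph{Step 1. Reduction to the vanishing of the degenerate terms.} Over a geometric point, every chain of length $n$ ending in $\cO(a)$ has the form \eqref{chain}. By \eqref{wPhi} the hypothesis therefore says that $\Phi^{n-1}M=0$. We show by descending induction that $\Phi^kM=0$ for all $k\geq0$.

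Suppose that $\Phi^kM=0$ with $1\leq k<n$, and put $r:=n-k$. For any $(k-1)$-fold iterate $N$, the stalks of $\widehat N$ at points with $\xi\neq0$ vanish by assumption. Those with $\xi=0$ are given by \eqref{wPhi}. By Thm.\ \ref{fourier} we obtain $\Phi^{k-1}M=0$ once we prove
\begin{equation}\label{goal}
w(\cA;L_\bullet)=0\quad\text{for all $\cA$ of rank $r$ and all chains of length $k$}
\end{equation}
over all extensions of $C$.

\emph{Step 2. Local vanishing at an arbitrary framed bundle.} We claim that if $0\leq k<n$ and $\Phi^kM=0$, then
\begin{equation}\label{local}
\int_{S_{n-k,k}}M(\cE_\Xi)\otimes\psi(\Xi)=0
\end{equation}
for every bundle $\cE$ framed at any closed point $x$, over any extension of $C$. For $k=0$ this says that $M=0$, so the claim also concludes the induction.

We may assume that $M$ has a nonzero stalk at some $\cE_\Xi$. By \eqref{bounds} the slopes of $\cE$ are then less than $\mu+2^k$. Hence $\cE':=\sHom(\cE,\cO(a))(-2^{k+1}x)$ has positive slopes. Since $H^1(\cE')=0$, there is a map $\phi_0\colon\cE\to\cO(a)$ congruent to the last coordinate modulo $t^{2^{k+1}}$.

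The bundle $\cE'$ is globally generated of rank at least $2$, and $K$ is infinite. So it has a section $\phi_1$ which is generically independent of $\phi_0$ and nonzero at the zeros of $\phi_0$. There are finitely many points where $\phi_0$ and $\phi_1$ are dependent. At each of them $\phi_0+c\phi_1$ vanishes for at most one $c\in K$. Thus some $\phi=\phi_0+c\phi_1$ is surjective.

The identity matrix with its last row replaced by $\phi$ is congruent to $1$ modulo $t^{2^{k+1}}$. By \eqref{bounds} it fixes every $\Xi\in S_{n-k,k}$. After composing the framing with this matrix, \eqref{local} follows from Prop.\ \ref{globloc}.

\emph{Step 3. A relation among the degenerate terms.} Suppose that \eqref{goal} fails. If $w(\cA;L_\bullet)\neq0$, then $\cA$ embeds into a bundle with slopes at most $\mu$, so $\deg\cA\leq r\mu$. Let $\delta$ be the largest such degree, taken over all chains of length $k$ and all extensions of $C$. After enlarging $C$, fix a chain $L^\circ_\bullet$ such that $w(\cdot\,;L_\bullet^\circ)$ is nonzero in degree $\delta$. Fix a point $x$ at which none of its maps $\xi_j$ vanishes.

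Let $\cA^\circ$ be any bundle of rank $r$ and degree $\delta$, with any basis $f_1,\dots,f_{r-1},f_r^\circ$ at $x$. Put $f_r:=t^{-k}f_r^\circ$, and let $\cA\supset\cA^\circ$ be the modification with basis $f_1,\dots,f_r$. It has degree $\delta+k$. Put $L_j:=L_j^\circ(-x)$ and form $J(\Xi)$ for $\cA$ and $L_\bullet$. We regard $S_{r,k}$ as a space of lattices with respect to the \emph{reordered} basis
\[
f_1,\dots,f_{r-1},\ l_1,\dots,l_k,\ f_r\ .
\]
Multiply \eqref{local} by $\Psi(\cE)$ and integrate over $\widetilde\cN$. We obtain
\begin{equation}\label{relation}
\int_{S_{r,k}}J(\Xi)\otimes\psi(\Xi)=0\ .
\end{equation}

Let $B^{n-1}$ be the span of the basis vectors other than $f_r$. Write $v\in\Omega/B^{n-1}$ as $y+\sum_jv_jl_j$, where
\[
y\in t^{1-2^k}B^{r-1}/B^{r-1}\ ,\qquad v_j\in t^{2^{j-1}-2^k}B/B\ .
\]
Put $\Xi_v:=B^{n-1}+B(f_r+v)$. For large $R$ the map
\[
U_{r,k-1}/V_{r,k-1}(t^RB)\times\Omega/B^{n-1}\to S_{r,k}\ ,\qquad(u,v)\mapsto u\Xi_v\ ,
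\]
is a base change of the affine fibration $U_{r,k-1}/V_{r,k-1}(t^RB)\to S_{r,k-1}$. So we may integrate over the pairs $(u,v)$ in \eqref{relation}.

\emph{Step 4. Only one stratum contributes.} Let $\rho_j\geq0$ be the largest pole order among $v_j,\dots,v_k$. Put $\rho_{k+1}:=0$ and $\lambda_j:=\rho_j-\rho_{j+1}\geq0$. Upper bounds on the $\rho_j$ are closed conditions. So by Lemma \ref{basic}(ii) the integral \eqref{relation} is a finite successive extension of the integrals over the strata on which $\lambda$ is constant.

The intersection of $\Xi_v$ with the $F$-span of $f_1,\dots,f_r,l_1,\dots,l_j$ is generated by $f_1,\dots,f_{r-1},l_1,\dots,l_j$ and
\[
h_j:=t^{\rho_{j+1}}(f_r+y+v_1l_1+\dots+v_jl_j)\ .
\]
Hence the $\lambda_j$ are the exponents in Lemma \ref{J}, and $\Xi_0=B^{r-1}+Bt^{\rho_1}(f_r+y)$. Neither changes when we apply $u$, since $u\in V(F)$. The degree of $\cA_{\Xi_0}$ is $\delta+k-\rho_1$. By Lemma \ref{J} and the maximality of $\delta$, the integrand has zero stalks unless
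\[
\lambda_1\leq\dots\leq\lambda_k\qquad\text{and}\qquad\rho_1=\lambda_1+\dots+\lambda_k\geq k\ .
\]
Consider a nonempty stratum with these properties. Then either $\lambda_k\geq2$ or $\lambda=(1,\dots,1)$.

Let $s$ be the least index with $\lambda_s>0$. The permitted pole order $2^k-2^{j-1}$ of $v_j$ decreases with $j$, so it is at least $\rho_j$ for every $j$. Thus the stratum is given by the following independent conditions: $y$ is arbitrary, $v_j\in t^{-\rho_s}B/B$ for $j<s$, and $v_j\in t^{-\rho_j}B^\times/B$ for $j\geq s$.

On this stratum $\Xi_v$ is a triangular family. Up to units its columns are $f_1,\dots,f_{r-1}$, $h_0$, $l_1,\dots,l_{s-1}$, $h_s,\dots,h_k$. So $z_j\in B$ for $j<s$, and $z_j=v_j/v_{j+1}$ for $s\leq j<k$. Let $u_j$ be the coefficient of $l_j$ in $ul_{j+1}$. Applying $u$ adds $u_j$ to $z_j$, whereas $\psi(u\Xi_v)=\psi(v_k+\sum u_j)$. The $u_j$ therefore cancel, and Lemma \ref{J} gives
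\[
J(u\Xi_v)\otimes\psi(u\Xi_v)\approx w\big(\cA_{\Xi_0};L_1(\lambda_1x),\dots,L_k(\lambda_kx)\big)\otimes\psi\Big(v_k-\sum_{j=s}^{k-1}\frac{v_j}{v_{j+1}}\Big)\ .
\]
The first factor depends only on $y$, and the second only on the $v_j$.

The class of $v_j/v_{j+1}$ in $t^{-\lambda_j}B^\times/B$ is well defined, because $\lambda_j\leq\lambda_{j+1}\leq\rho_{j+1}$. Given this class and $v_{j+1}$, the possible $v_j$ form a torsor under $t^{-\rho_{j+1}}B/B$. Hence
\[
(v_1,\dots,v_k)\mapsto(v_s/v_{s+1},\dots,v_{k-1}/v_k,v_k)\in\prod_{j=s}^kt^{-\lambda_j}B^\times/B
\]
is an affine fibration. Up to a shift, the integral of the second factor is then a product of the integrals \eqref{gauss}. It is zero if $\lambda_k\geq2$, and it is a shift of $\one$ if $\lambda=(1,\dots,1)$. The latter stratum is nonempty since $k-j+1\leq2^k-2^{j-1}$ for $1\leq j\leq k$.

\emph{Step 5. The contradiction.} For $\lambda=(1,\dots,1)$ we have $L_j(\lambda_jx)=L_j^\circ$ and $\Xi_0=B^{r-1}+B(f_r^\circ+t^ky)$. Put $\nu:=2^k-k-1\geq0$. The map $y\mapsto t^ky$ is an affine fibration onto $t^{-\nu}B^{r-1}/B^{r-1}$. So \eqref{relation} reduces to
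\[
\int_{y\in t^{-\nu}B^{r-1}/B^{r-1}}w(\cA^\circ_{\Theta_y};L^\circ_\bullet)=0\ .
\]
This holds for every framed bundle $\cA^\circ$ of degree $\delta$ over every extension of $C$. By Lemma \ref{radon}, $w(\cdot\,;L^\circ_\bullet)$ vanishes in degree $\delta$. This contradicts the choice of $L_\bullet^\circ$ and proves \eqref{goal}.
\end{proof}

\begin{rems}
\begin{enumerate}
\item Let $G=\GL_n(\Qp)$, $a=0$ and $\bm=(1,\dots,1)$, so that $\Delta$ is the set of simple roots. The $L_j$ have degree zero. Once they are trivialized, $\cN$ becomes the classifying stack of the unitriangular subgroup of $G$. Thus $\W_{0,\bm}(\pi)$ is the shifted homology of this subgroup with coefficients in $\pi$, twisted by the universal generic character $u\mapsto\prod_\alpha(1+X_\alpha)^{u_\alpha}$. This is the sense in which our functors extend those of \cite{Col,Z2}. We do not claim a comparison theorem with the underived functor of \cite{Z2}.
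\item More variables are really needed. By Lemma \ref{amice} the functor of the previous remark kills the trivial representation of $\GL_2(\Qp)$. Now take $G=\GL_2(K)$, $a=1$ and $m_1=d+2$. An extension of $\cO(1)$ by $\cO(-1)$ is a trivial bundle exactly when it does not split. So by Prop.\ \ref{orthH} and Lemma \ref{basic}(ii) the trivial representation is sent to $\one[-1]$, the shifted trivial $(\varphi,\Gamma)$-module in $d+2$ variables.
\item The bound on the slopes in Thm.\ \ref{nonvan} cannot be dropped. By Prop.\ \ref{orthH} all the $\W_{a,\bm}$ vanish on the constant sheaf on $\Bun_n$. The bound on $a$ is probably far from optimal.
\item It remains open for which $\pi$ the objects $\W_{a,\bm}(\pi)$ have finite rank. In view of Prop.\ \ref{hecke}, such a finiteness theorem is what one would need next in order to extract Galois representations from Cor.\ \ref{main}.
\end{enumerate}
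\end{rems}

\end{document}
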